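\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\1}{\mathbf 1}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\pO}{\partial\Omega}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\title[Steady states of the Boltzmann equation far from equilibrium]{Existence, lower mass bounds, and a continuation criterion for the stationary Boltzmann equation far from equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stationary Boltzmann equation for hard spheres in a bounded three-dimensional domain with diffusely reflecting walls. First, we show that a positive, bounded steady state exists for every continuous wall temperature, every continuous tangential wall velocity, and every value of the maximal density. Equivalently, the Knudsen number, measured by the shortest mean free path, is arbitrary. We assume no smallness, symmetry or convexity, and the collision kernel is not truncated. Next, we show that an upper bound on the mass density alone implies Gaussian bounds from above and from below for any steady state. The proof carries the mass-spreading method of Henderson, Snelson and Tarfulea over to a problem without initial data, where the size of the core of mass is itself unknown. Finally, we obtain a continuation criterion: a given total mass is attained unless there are steady states of smaller mass with arbitrarily large density. Whether the latter can happen is left open.
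\end{abstract}

\maketitle

\section{Introduction}

\subsection{The stationary Boltzmann equation}
Let $\Omega\subset\R^3$ be a bounded, connected open set with $C^2$ boundary, outer unit normal $n$ and diameter $d$. A steady flow of a rarefied gas of hard spheres in $\Omega$ is described by a density $f(x,v)\geq 0$ solving
\begin{equation}\label{e:boltz}
v\cdot\nabla_x f = Q^+(f,f)-\nu[f]f, \qquad (x,v)\in\Omega\times\R^3.
\end{equation}
The gain term and the collision frequency are
\[
Q^+(g,h)(v)=\frac1{4\pi}\int_{\R^3}\int_{\Sp}|v-v_*|\,g(v')h(v_*')\dd\sigma\dd v_*,\qquad \nu[g](v)=\int_{\R^3}|v-w|\,g(w)\dd w,
\]
where $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. The wall has a continuous temperature $T_w:\pO\to(0,\infty)$ and a continuous velocity $U_w:\pO\to\R^3$ with $U_w\cdot n=0$. It reflects particles diffusely:
\begin{equation}\label{e:bc}
f(x,v)=\mu(x,v)\,j(x)\quad\text{for } x\in\pO,\ v\cdot n(x)<0,\qquad
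\mu=\frac{1}{2\pi T_w^2}\exp\Big(-\frac{|v-U_w|^2}{2T_w}\Big).
\end{equation}
Here and below, we write
\begin{align*}
j(x)=j[f](x)&=\int_{v\cdot n(x)>0}f(x,v)\,v\cdot n(x)\dd v, &&\mbox{(wall flux)}\\
\rho(x)=\rho[f](x)&=\int_{\R^3}f(x,v)\dd v, &&\mbox{(mass density)}\\
E(x)&=\int_{\R^3}|v|^2f(x,v)\dd v. &&\mbox{(energy density)}
\end{align*}
The integral of $\mu|v\cdot n|$ over either half-space $\{\pm v\cdot n>0\}$ is $1$, so no mass crosses the wall. We fix $b\geq1$ such that
\begin{equation}\label{e:mu}
b^{-1}e^{-b|v|^2}\leq\mu(x,v)\leq b\,e^{-|v|^2/b}.
\end{equation}

Since the vessel is closed, one more condition is needed to fix the amount of gas. This is the same as fixing the Knudsen number: $F$ solves \eqref{e:boltz} with the right-hand side divided by $\mathrm{Kn}$ exactly when $F/\mathrm{Kn}$ solves \eqref{e:boltz}. If $T_w$ is not constant, no Maxwellian is a solution. It is a long-standing problem to show that such non-equilibrium steady states exist when neither the variation of the wall data nor the amount of gas is small (see the survey \cite{EM}). In this paper we prove that they do, with the amount of gas measured by the maximum of $\rho$.

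\subsection{Main results}
Let $\vv=(1+|v|^2)^{1/2}$. For $x\in\Ob$ and $\omega\in\Sp$, the backward ray from $x$ has length and endpoint
\[
\ell(x,\omega)=\sup\{s\geq0: x-s'\omega\in\Omega\text{ for all }0<s'<s\},\qquad x_b(x,\omega)=x-\ell(x,\omega)\,\omega.
\]

\begin{definition}\label{d:sol}
A \emph{solution} is a Borel function $f\geq0$ on $\Ob\times(\R^3\setminus\{0\})$ such that $\vv^kf$ is bounded for every $k$, the map $x\mapsto f(x,\cdot)$ is continuous from $\Ob$ to $L^1(\R^3)$, and at every point, with $\omega=v/|v|$,
\begin{equation}\label{e:mild}
f(x,v)=e^{-\tau(\ell)}\mu(x_b,v)\,j(x_b)+\frac1{|v|}\int_0^{\ell}e^{-\tau(s)}Q^+(f,f)(x-s\omega,v)\dd s.
\end{equation}
Here $\tau(s)=|v|^{-1}\int_0^s\nu[f](x-s'\omega,v)\dd s'$.
\end{definition}

For a solution, $\nu[f]$ and $Q^+(f,f)$ are continuous (Lemma \ref{l:gain}). Hence $f$ is $C^1$ along every chord of $\Omega$, and \eqref{e:boltz} holds there pointwise. If $\Omega$ is convex, $f$ is continuous on $\Omega\times(\R^3\setminus\{0\})$.

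Our first result is the existence of steady states for arbitrary wall data.

\begin{theorem}\label{t:exist}
For every $m>0$, the problem \eqref{e:boltz}--\eqref{e:bc} has a solution with $\max_{\Ob}\rho=m$.
\end{theorem}

Equivalently, for every $\mathrm{Kn}\in(0,\infty)$ there is a steady state with Knudsen number $\mathrm{Kn}$ and maximal density $1$. No claim of uniqueness is made.

Theorem \ref{t:exist} rests on the following a priori estimate, which applies to all solutions.

\begin{theorem}\label{t:mass}
Let $m_0>0$. There is $C>0$, depending only on $m_0$, $\Omega$ and $b$, such that every solution with $m:=\max_{\Ob}\rho\in(0,m_0]$ satisfies
\[
C^{-1}m\,e^{-b|v|^2}\leq f(x,v)\leq C\,m\,e^{-|v|^2/C}\qquad\text{for all }x\in\Ob,\ v\neq0.
\]
\end{theorem}

Nothing is assumed here about the energy, the entropy, or a lower bound for the density or the wall flux. In particular, the density satisfies a Harnack inequality $\max\rho\leq C\min\rho$, and the temperature of the gas is bounded above and below.

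Finally, we turn to the other common normalization, by the total mass $\int_\Omega\rho\dd x$.

\begin{theorem}\label{t:cont}
Let $M>0$. At least one of the following holds:
\begin{enumerate}[(i)]
\item there is a solution with total mass $M$;
\item for every $m>0$, there is a solution with total mass less than $M$ and $\max_{\Ob}\rho=m$.
\end{enumerate}
Moreover, {\rm (i)} holds for all $M$ below a positive threshold depending only on $\Omega$ and $b$.
\end{theorem}

Thus, concentration of the density in $x$ is the only possible obstruction to reaching a given total mass. We do not rule it out, and so we do not prove that every total mass is attained.

\subsection{Related work}

As far as we know, all earlier existence results for the untruncated equation in a bounded three-dimensional domain are perturbative. For wall data close to a constant, steady states were constructed by Guiraud \cite{Guiraud} in convex domains and by Esposito-Guo-Kim-Marra \cite{EGKM} in general ones. This theory has been extended to soft potentials \cite{DHWZ} and, recently, to Maxwell boundary conditions \cite{Medina}. See \cite{KimSeo} for the corresponding problem for the Landau equation. The other perturbative regime, that of large Knudsen numbers, is treated in Maslova's book \cite{Maslova}.

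For large data, the closest work is that of Arkeryd and Nouri. Following the measure solutions of \cite{ACI}, they constructed $L^1$ solutions in a slab, with a prescribed weighted mass \cite{AN98,AN00}. They also treated symmetric flows between coaxial cylinders \cite{AN05}. For convex domains in several dimensions and given inflow, they obtained $L^1$ solutions after removing the collisions that involve slow particles \cite{AN02}. The reason for this truncation is that the natural estimates control $|v|^2f$, and do not stop mass from piling up at $v=0$. Theorem \ref{t:exist} needs no truncation and gives bounded solutions. Its boundary condition and normalization differ from those of \cite{AN02}, so it does not contain that result.

\subsection{Self-generating lower bounds}\label{s:self}

Our starting point is the work of Henderson, Snelson and Tarfulea \cite{HST} on the Landau equation. They observed that the coercivity of a collision operator need not be assumed. A core of mass in a small set of velocities makes the operator coercive at all velocities, because its coefficients are nonlocal in $v$. A representation of $f$ along backward trajectories then carries such a core to every position, with constants that involve only upper bounds. As a result, upper bounds alone suffice to continue a solution. The method was later applied to the non-cutoff Boltzmann equation \cite{HST2} and to the Landau-Fermi-Dirac equation \cite{GH}. Earlier lower bounds for time-dependent Boltzmann equations are in \cite{PW,Mouhot,Briant}.

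In the present setting, the coercivity in question is a lower bound for $\nu[f]$, and the representation is \eqref{e:mild}. The main difference is that there is no initial datum to supply the core. The only candidate is the gas emitted by the wall, and its intensity $j$ is part of the unknown. A priori, the vessel could hold a very cold gas of density $m$ that hardly touches the wall.

\subsection{Proof ideas}

The proof of Theorem \ref{t:mass} treats large velocities first. In the norm $\sup|v|^kf$, the collisions of a fast particle with much slower ones contribute only $O(m/k)$ times the norm, as in the homogeneous estimates of Carleman and Arkeryd \cite{Carleman,Ark83}. So this norm can be large only if fast particles have a density of order one at some point. We show that they then do so on a set of positive volume, which the energy balance forbids.

With this decay, a particle of speed at least one crosses $\Omega$ without collision with a probability that is bounded below. This spreads a core of size $\Lambda=\int_{\pO}j\dd S$ to every point. To show that $\Lambda$ is comparable to $m$, we distinguish two cases. If the total mass is small, most rays meet little gas, and we iterate \eqref{e:mild} twice, in the spirit of \cite{Guo}. Otherwise, a small $\Lambda$ would mean that the core collides with a large amount of cold gas. This would produce more entropy than the wall can remove. The use of an incoming beam together with the entropy production is an idea from the slab theory of Arkeryd and Nouri \cite{AN98,AN00}.

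Once $\nu[f]\geq cm$, the upper bound follows from an estimate of $Q^+$ that is sublinear in $\|f\|_{L^\infty}$. For existence, we truncate the coefficients and apply a fixed point theorem in which the strength of the collisions is one of the unknowns. Theorem \ref{t:mass} shows that the truncations are inactive at the fixed point.

\subsection{Organization of the paper}
Section \ref{s:prelim} contains the estimates on the gain term and the geometric facts that we need. Decay in velocity is proved in Section \ref{s:decay}. In Section \ref{s:mass}, we establish mass-spreading and deduce Theorem \ref{t:mass}. Theorems \ref{t:exist} and \ref{t:cont} are proved in Section \ref{s:exist}.

\section{Preliminaries}\label{s:prelim}

\subsection{The gain term}
In this subsection, $g$ and $h$ are nonnegative integrable functions of $v$, and
\[
\rho=\int_{\R^3} g\dd v,\qquad \rho_r=\int_{|v|\geq r}g\dd v.
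\]
We use Carleman's representation \cite{Carleman}, which defines $Q^+$ at every $v$:
\begin{equation}\label{e:carleman}
Q^+(g,h)(v)=\frac1\pi\iint g(u)h(w)\,\delta\big((u-v)\cdot(w-v)\big)\dd u\dd w=\frac1\pi\int_{\R^3}\frac{g(u)}{|u-v|}\int_{\Pi(v,u)}h\dd A\dd u.
\end{equation}
Here $\Pi(v,u)$ is the plane through $v$ orthogonal to $u-v$. The operator is symmetric in $(g,h)$, and only pairs with $|u|^2+|w|^2\geq|v|^2$ contribute. The rescaled function $g^r(v)=r^3g(rv)$ has the same mass as $g$, and
\begin{equation}\label{e:scale}
Q^+(g^r,g^r)(v)=r^2Q^+(g,g)(rv).
\end{equation}
We also record two elementary facts. If $|u|\leq\eps|v|$ with $\eps\leq\frac12$, then
\begin{equation}\label{e:slow}
|u-v|\geq|v|/2,\qquad \dist(0,\Pi(v,u))\geq(1-\eps^2)^{1/2}|v|.
\end{equation}
For any plane $\Pi$, any $a>0$ and any $k>2$,
\begin{equation}\label{e:plane}
\int_{\Pi\cap\{|w|\geq a\}}|w|^{-k}\dd A\leq\frac{2\pi}{k-2}\,a^{2-k}.
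\end{equation}

Let $\mathcal RF(\omega)$ denote the integral of a function $F$ on $\Sp$ over the great circle orthogonal to $\omega$. We use the known inequality
\begin{equation}\label{e:funk}
\|\mathcal RF\|_{L^3(\Sp)}\leq C\|F\|_{L^{3/2}(\Sp)},
\end{equation}
see \cite{Christ}. It is Busemann's intersection inequality for star bodies in $\R^3$, see \cite{Gardner}. Also, $\mathcal R$ is compact on $L^2(\Sp)$, since it multiplies spherical harmonics of degree $l$ by $2\pi P_l(0)$, which tends to zero.

Part (b) of the next lemma is a pointwise form of Lions' compactness property \cite{Lions}.

\begin{lemma}\label{l:gain}
\begin{enumerate}[(a)]
\item $Q^+(g,g)(v)\leq C\|g\|_{L^\infty}^{2/3}\rho^{4/3}$ for all $v$.
\item If $0\leq g_i\leq C\vv^{-6}$, $g_i\rightharpoonup g$ weakly-$*$ in $L^\infty$, and $v_i\to v$, then $Q^+(g_i,g_i)(v_i)\to Q^+(g,g)(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
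Let $F(\omega)=\int_0^\infty g(v+r\omega)\,r\dd r$. In polar coordinates centered at $v$, \eqref{e:carleman} reads
\[
Q^+(g,g)(v)=\frac1\pi\int_{\Sp}F\,\mathcal RF\dd\omega .
\]
For every $a>0$, we have $F\leq a^2\|g\|_{L^\infty}+a^{-1}\int_0^\infty g(v+r\omega)r^2\dd r$. Optimizing in $a$ and integrating gives $\int_{\Sp} F^{3/2}\leq C\|g\|_{L^\infty}^{1/2}\rho$. Now (a) follows from H\"older's inequality and \eqref{e:funk}.

For (b), the functions $F_i$ associated with $(g_i,v_i)$ are uniformly bounded. For continuous $\phi$,
\[
\int_{\Sp}F_i\,\phi\dd\omega=\int_{\R^3} g_i(w)\,\phi\Big(\frac{w-v_i}{|w-v_i|}\Big)\frac{\dd w}{|w-v_i|}\longrightarrow\int_{\Sp}F\phi\dd\omega .
\]
Hence $F_i\rightharpoonup F$ and $\mathcal RF_i\to\mathcal RF$ in $L^2(\Sp)$.
\end{proof}

The next three lemmas concern large velocities.

\begin{lemma}\label{l:high}
Let $k\geq6$ and $g\leq N|v|^{-k}$. Then, for $v\neq0$ and $r=|v|/k$,
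\begin{align}
Q^+(g,g)(v)&\leq\frac{C_0}k\,\rho\,N|v|^{1-k}+C_k\big(N|v|^{-k}\big)^{2/3}\rho_r^{4/3},\label{e:high1}\\
Q^+(g,g)(v)&\leq\Big(\frac{C_0}k\,\rho+C_k\,\rho_r\Big)N|v|^{1-k},\label{e:high2}
\end{align}
where $C_0$ is an absolute constant.
\end{lemma}
\begin{proof}
With $h=g\1_{\{|w|\geq r\}}$, we have $Q^+(g,g)\leq2Q^+(g-h,g)+Q^+(h,h)$. In the first term, use \eqref{e:carleman}, \eqref{e:slow} with $\eps=1/k$, and \eqref{e:plane}, noting that $(1-k^{-2})^{1-k/2}$ is bounded in $k$. In the second, use Lemma \ref{l:gain}(a) and $h\leq Nr^{-k}$. This gives \eqref{e:high1}. Since $\rho_r\leq C_kN|v|^{3-k}$, \eqref{e:high2} follows.
\end{proof}

\begin{lemma}\label{l:weight}
Let $A\geq1$ and $\eps>0$. There is $k_1\geq6$ such that, for each $k\geq k_1$, the following holds with $C=C(k,A,\eps)$. If $\int\vv^2g\dd v\leq A$ and $g\leq N\vv^{-k}$, then
\[
Q^+(g,g)\leq(\eps N+C)\vv^{1-k}.
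\]
\end{lemma}
\begin{proof}
Take $k_1\geq 6$ with $C_0A/k_1\leq\eps/4$. Since $\rho_{|v|/k}\leq Ak^2|v|^{-2}$, \eqref{e:high2} gives the claim for $|v|\geq R$, for some $R=R(k,A,\eps)$. For $|v|\leq R$, use Lemma \ref{l:gain}(a) and Young's inequality.
\end{proof}

When $g$ is concentrated near the origin, $Q^+(g,g)(v)$ involves integrals of $g$ over planes, which the mass of fast particles does not control. Integrating along a ray of velocities removes this difficulty.

\begin{lemma}\label{l:ray}
Let $k\geq6$ and $B,r>0$. Suppose that $\rho\leq B$ and $g\leq Br^{k-3}|v|^{-k}$. Then, for all $L\geq4$ and $\omega\in\Sp$,
\[
\int_r^\infty Q^+(g,g)(t\omega)\,t\dd t\leq C\big(L^{3-k}+\rho_{r/L}\big),
\]
where $C$ depends only on $k$ and $B$.
\end{lemma}
\begin{proof}
By \eqref{e:scale}, we may take $r=1$. Let $g_0$, $g_1$, $g_2$ be the restrictions of $g$ to $\{|w|<1/L\}$, $\{1/L\leq|w|\leq L/2\}$ and $\{|w|>L/2\}$. For $t\geq1$, we have $Q^+(g_0,g_0)(t\omega)=0$. Applying \eqref{e:high2} to $g_1+g_2$ gives
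\[
Q^+(g_1+g_2,g_1+g_2)(t\omega)\leq C\rho_{1/L}\,t^{1-k}.
\]
By \eqref{e:slow} and \eqref{e:plane}, $Q^+(g_0,g_2)(t\omega)\leq Ct^{-1}(t+L)^{2-k}$. These two terms contribute at most $C\rho_{1/L}+CL^{3-k}$.

For the remaining term, let $p(t)=(u-t\omega)\cdot(w-t\omega)$. By \eqref{e:carleman} and the coarea formula,
\[
\int_1^\infty Q^+(g_0,g_1)(t\omega)\,t\dd t=\frac1\pi\iint g_0(u)g_1(w)\sum_{t\geq1,\ p(t)=0}\frac{t}{|p'(t)|}\dd u\dd w .
\]
At a root of $p$, one has $tp'(t)=t^2-u\cdot w$. This is at least $t^2/2$, because $|u\cdot w|\leq\frac12$. So the sum is at most $4$, and the integral is at most $CB\rho_{1/L}$.
\end{proof}

For small velocities, we need a bound that improves when $g$ occupies few directions.

\begin{lemma}\label{l:low}
Suppose that $g(w)\leq|w|^{-5/2}\xi(w/|w|)$, where $0\leq\xi\leq N$ on $\Sp$. Then, for $v\neq0$,
\[
Q^+(g,g)(v)\leq C\rho\,N^{5/7}\|\xi\|_{L^1}^{2/7}\,|v|^{-3/2}.
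\]
\end{lemma}
\begin{proof}
By \eqref{e:scale}, we may take $|v|=1$. For $L\geq2$, let $g_0$, $g_1$, $g_2$ be the restrictions of $g$ to $\{|w|<\frac12\}$, $\{\frac12\leq|w|\leq L\}$ and $\{|w|>L\}$. Then
\[
Q^+(g,g)\leq2Q^+(g_0,g)+2Q^+(g_2,g_1+g_2)+Q^+(g_1,g_1).
\]
If $|u|<\frac12$, then $\Pi(v,u)=\{w\cdot e=D\}$ with $e\in\Sp$ and $D\geq\frac12$. Parametrize this plane by $\omega=w/|w|$, so that $|w|=D/(\omega\cdot e)$ and $\dd A=D^{-1}|w|^3\dd\omega$. This gives
\[
\int_{\Pi(v,u)}g\dd A\leq C\int_{\Sp}\frac{\xi(\omega)}{|\omega\cdot e|^{1/2}}\dd\omega\leq C\|\xi\|_{L^3}\leq CN^{2/3}\|\xi\|_{L^1}^{1/3}.
\]
So the first term is at most $C\rho N^{2/3}\|\xi\|_{L^1}^{1/3}$. In the second term, $|u-v|\geq L/2$, and \eqref{e:plane} gives the bound $C\rho N/L$. Since $\int g_1\leq2L^{1/2}\|\xi\|_{L^1}$, Lemma \ref{l:gain}(a) bounds the third term by $C\rho N^{2/3}L^{1/6}\|\xi\|_{L^1}^{1/3}$. Choose $L=2(4\pi N/\|\xi\|_{L^1})^{2/7}$.
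\end{proof}

\subsection{Trajectories and the wall}
Call $(x,\omega)\in\Ob\times\Sp$ \emph{regular} if $\omega\cdot n(x_b)<0$ and, in case $x\in\pO$, also $\omega\cdot n(x)\neq0$. The functions $\ell$ and $x_b$ are continuous at regular points. For every $x\in\Ob$, almost every $\omega$ is regular, by Sard's theorem applied to the radial projection of $\pO\setminus\{x\}$ from $x$.

We use \eqref{e:mild} in two ways. Dropping the exponentials gives
\begin{equation}\label{e:U1}
f(x,v)\leq\mu(x_b,v)j(x_b)+\frac1{|v|}\int_0^\ell Q^+(f,f)(x-s\omega,v)\dd s.
\end{equation}
Alternatively, follow the backward ray until it reaches the wall or until a clock of rate $\nu[f]$ rings. If $\nu[f]>0$, then $f(x,v)$ is the expected value of $\mu j$ in the first event and of $Q^+(f,f)/\nu[f]$ in the second. Hence
\begin{equation}\label{e:U2}
\min\Big\{\mu(x_b,v)j(x_b),\ \inf_{y\in\Omega}\frac{Q^+(f,f)}{\nu[f]}(y,v)\Big\}\leq f(x,v)\leq\mu(x_b,v)j(x_b)+\sup_{y\in\Omega}\frac{Q^+(f,f)}{\nu[f]}(y,v).
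\end{equation}
For $\phi\geq0$ on $\Omega$ and every $x\in\Ob$, polar coordinates give
\begin{equation}\label{e:polar}
\int_{\Sp}\int_0^{\ell}\phi(x-s\omega)\dd s\dd\omega\leq\int_\Omega\frac{\phi(y)}{|x-y|^2}\dd y\leq C\|\phi\|_{L^\infty}^{2/3}\|\phi\|_{L^1}^{1/3}.
\end{equation}

For $x\neq y$ in $\pO$, let
\[
K(x,y)=\frac{|n(x)\cdot(x-y)|\,|n(y)\cdot(x-y)|}{|x-y|^4}
\]
if the open segment from $x$ to $y$ lies in $\Omega$. Let $K=0$ in all other cases. The kernel $K$ is symmetric, and it is bounded because $\pO$ is $C^2$. Changing variables from $\omega$ to $y=x_b(x,\omega)$ gives
\begin{equation}\label{e:K}
\int_{\omega\cdot n(x)>0}j(x_b)\,\omega\cdot n(x)\dd\omega=\int_{\pO}K(x,y)j(y)\dd S(y)=:\mathcal Kj(x).
\end{equation}
The following lemma spreads mass along the wall. Chains of chords are used in the same way for the collisionless gas in \cite{BF}.

\begin{lemma}\label{l:wall}
For each $\delta>0$, there is $c=c(\delta,\Omega)>0$ such that every continuous $j\geq0$ with $j\geq\delta\,\mathcal Kj$ satisfies $j\geq c\int_{\pO}j\dd S$.
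\end{lemma}
\begin{proof}
The set $\{K>0\}$ is open and $K$ is continuous on it, so $K$ is lower semicontinuous. Consider the equivalence relation on $\pO$ generated by the pairs with $K(x,y)>0$. Since $\mathcal K1=\pi$, every point belongs to such a pair. The classes are therefore open, and hence closed.

Suppose that $Z$ is a class and $Z'=\pO\setminus Z$ is not empty. As $\Omega$ is connected, some $p\in\Omega$ has the same distance $r$ to $Z$ and to $Z'$. The ball $B_r(p)\subset\Omega$ touches $Z$ at a point $x$ and $Z'$ at a point $y$. The chord from $x$ to $y$ lies in this ball, and the normals at $x$ and $y$ are radial. So $K(x,y)>0$, a contradiction.

Thus there is only one class. It follows that for each $(x,y)$, the kernel $K_i$ of some power $\mathcal K^i$ is positive at $(x,y)$. Each $K_i$ is lower semicontinuous by Fatou's lemma. By compactness, $K_1+\dots+K_{i_0}$ has a positive lower bound for some $i_0$. Since $j\geq\delta^i\mathcal K^ij$ for all $i$, the lemma follows.
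\end{proof}

\subsection{Conservation laws}
For a solution $f$, define
\[
m=\max_{\Ob}\rho,\qquad\lambda=\max_{\pO}j,\qquad\Lambda=\int_{\pO}j\dd S.
\]

\begin{lemma}\label{l:energy}
There is $C=C(\Omega,b)$ such that $\Lambda\leq C\lambda$, $\lambda\leq Cm$, and
\[
\int_{\pO}\int_{\R^3}\vv^2f\,|v\cdot n|\dd v\dd S+\int_\Omega E\dd x\leq C\Lambda .
\]
In particular, $\Lambda>0$ if $m>0$.
\end{lemma}
\begin{proof}
The first bound is clear. At a point of the wall, the incoming particles alone have density $j\int_{v\cdot n<0}\mu\dd v\geq cj$. This gives $\lambda\leq Cm$.

Green's formula holds for $f$, by integration along chords. Since collisions conserve mass and energy, the total outgoing flux of $\vv^2f$ equals the total incoming flux, which is at most $C\Lambda$ by \eqref{e:bc}. Finally, fix $x_0\in\Omega$ and test \eqref{e:boltz} with $(x-x_0)\cdot v$. Since collisions conserve momentum,
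\[
\int_\Omega E\dd x=\int_{\pO}\int_{\R^3}(x-x_0)\cdot v\;f\;v\cdot n\dd v\dd S\leq C\Lambda. \qedhere
\]
\end{proof}

\section{Decay in velocity}\label{s:decay}

In this section and the next, $f$ is a solution with $0<m\leq m_0$. The constants $c$ and $C$ depend only on $m_0$, $\Omega$ and $b$. We write $\rho_r(x)=\int_{|v|\geq r}f(x,v)\dd v$.

\begin{proposition}\label{p:decay}
There is $k\geq6$, depending only on $m_0$ and $d$, such that $f\leq C\lambda|v|^{-k}$. Consequently,
\begin{equation}\label{e:upper}
E\leq Cm,\qquad\nu[f]\leq Cm\vv .
\end{equation}
\end{proposition}

\begin{proof}
Fix $k\geq6$ with $C_0m_0d/k\leq\frac14$, where $C_0$ is the constant in Lemma \ref{l:high}. Let $N=\sup|v|^kf$, which is finite and positive. We may assume that $N\geq\Gamma\lambda$, where $\Gamma$ is a large constant to be chosen. Pick $(x,v)$ with $|v|^kf(x,v)\geq\frac34N$, and set
\[
r=|v|/k,\qquad\eta=Nr^{3-k},\qquad P=\sup_{\Ob}\rho_r .
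\]

\subsubsection*{Step 1: Fast particles are dense at some point}
By \eqref{e:U1} and \eqref{e:high1},
\[
\tfrac34N\leq C\lambda+\tfrac14N+C|v|^{k-1}\big(N|v|^{-k}\big)^{2/3}P^{4/3}.
\]
For $\Gamma$ large, $C\lambda\leq N/4$, and we obtain $\eta\leq CP^4$. On the other hand, $P\leq m_0$, and integrating $f\leq N|w|^{-k}$ over $\{|w|\geq r\}$ gives $P\leq C\eta$. Therefore
\begin{equation}\label{e:eta}
P\geq c_1,\qquad\eta\leq C,
\end{equation}
with constants that do not depend on $\Gamma$.

\subsubsection*{Step 2: Fast particles have total mass of order one}
By \eqref{e:eta}, Lemma \ref{l:ray} applies to $f(y,\cdot)$ for every $y$, with $B\leq C$. Integrate \eqref{e:U1} over the velocities of size at least $r$, in polar coordinates. With \eqref{e:polar}, we find for every $y\in\Ob$ and $L\geq4$ that
\begin{align*}
\rho_r(y)&\leq C\lambda r^{3-k}+\int_{\Sp}\int_0^\ell\int_r^\infty Q^+(f,f)(y-s\omega,t\omega)\,t\dd t\dd s\dd\omega\\
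&\leq C\frac{\eta}{\Gamma}+CL^{3-k}+C\Big(\int_\Omega\rho_{r/L}\dd x\Big)^{1/3}.
\end{align*}
Fix $\Gamma$ and $L$ so that each of the first two terms is at most $c_1/4$. Taking the supremum in $y$, we get $\int_\Omega\rho_{r/L}\dd x\geq c$.

\subsubsection*{Step 3: The energy balance}
By Step 2 and Lemma \ref{l:energy}, $c\,(r/L)^2\leq\int_\Omega E\dd x\leq C\lambda$. Since $k\geq6$ and $\lambda\leq Cm_0$,
\[
N=\eta\,r^{k-3}\leq C\lambda^{(k-3)/2}\leq C\lambda .
\]
This proves the first claim. It implies $E\leq\rho+C\lambda\leq Cm$, and the bound on $\nu[f]$ follows.
\end{proof}

\section{Mass-spreading}\label{s:mass}

We begin with the lower bounds contained in Theorem \ref{t:mass}.

\begin{proposition}\label{p:mass}
We have $\Lambda\geq cm$, $j\geq cm$, $\nu[f]\geq cm\vv$, and $f\geq cm\,e^{-b|v|^2}$.
\end{proposition}

\subsection{Proof of Proposition \ref{p:mass}}
There are four steps. The first produces a core of size $\Lambda$ at every point. The second and third show that $\Lambda\geq cm$. The last one spreads the core to small velocities. Let $\mathcal A=\{1\leq|v|\leq2\}$.

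\subsubsection*{Step 1: Spreading mass in $x$}
By \eqref{e:upper}, $\tau(\ell)\leq C\vv/|v|$. Keeping only the first term of \eqref{e:mild}, we have
\[
f(x,v)\geq c\,e^{-C/|v|}e^{-b|v|^2}j(x_b).
\]
For $x\in\pO$, multiply by $v\cdot n$ and integrate over the outgoing velocities. By \eqref{e:K}, this gives $j\geq c\,\mathcal Kj$. Lemma \ref{l:wall} now implies
\begin{equation}\label{e:core}
j\geq c\Lambda\ \text{ on }\pO,\qquad f(x,v)\geq c\Lambda\,e^{-C/|v|}e^{-b|v|^2}\ \text{ for all }x\in\Ob,\ v\neq0.
\end{equation}
In particular, $f\geq c\Lambda$ on $\Ob\times\mathcal A$.

\subsubsection*{Step 2: The size of the core when the total mass is small}
We claim that there is $\eps_0>0$, depending only on $m_0$, $\Omega$ and $b$, such that
\begin{equation}\label{e:step2}
\int_\Omega\rho\dd x\leq\eps_0\quad\Longrightarrow\quad m\leq C\Lambda .
\end{equation}
The constants in this step do not depend on $\eps_0$. Let $X(x,\omega)=\int_0^\ell\rho(x-s\omega)\dd s$. By \eqref{e:polar},
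\[
\int_{\Sp}X(x,\omega)\dd\omega\leq C\eps_0^{1/3}\qquad\text{for all }x\in\Ob .
\]
Let $N=\sup|v|^{5/2}f<\infty$. Lemma \ref{l:low} with $\xi\equiv N$ gives
\begin{equation}\label{e:lin}
Q^+(f,f)(x,v)\leq C\rho(x)N|v|^{-3/2}.
\end{equation}
Inserting this in \eqref{e:U1}, we find
\[
|v|^{5/2}f(x,v)\leq\xi_x(\omega):=\min\{N,\ C\lambda+CNX(x,\omega)\},\qquad\|\xi_x\|_{L^1}\leq C\big(\lambda+\eps_0^{1/3}N\big).
\]
Now apply Lemma \ref{l:low} at each $x$ with $\xi=\xi_x$, and use \eqref{e:U1} once more:
\[
N\leq C\lambda+CN^{5/7}\big(\lambda+\eps_0^{1/3}N\big)^{2/7}.
\]
For $\eps_0$ small, Young's inequality yields $N\leq C\lambda$. With Proposition \ref{p:decay}, we have $f\leq C\lambda\min\{|v|^{-5/2},|v|^{-k}\}$. Hence $m\leq C\lambda$.

It remains to compare $\lambda$ with $\Lambda$. By \eqref{e:lin} and \eqref{e:high2},
\[
Q^+(f,f)(x,v)\leq C\lambda\,\rho(x)\min\{|v|^{-3/2},|v|^{1-k}\}.
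\]
The minimum is integrable over $\R^3$. For $x\in\pO$, multiply \eqref{e:U1} by $v\cdot n$ and integrate over the outgoing velocities. Since $K$ is bounded,
\[
j(x)\leq C\,\mathcal Kj(x)+C\lambda\int_{\Sp}X(x,\omega)\dd\omega\leq C\Lambda+C\eps_0^{1/3}\lambda .
\]
After decreasing $\eps_0$, we get $\lambda\leq C\Lambda$. This proves \eqref{e:step2}, and we fix $\eps_0$.

\subsubsection*{Step 3: The size of the core when the total mass is not small}
Suppose now that $\int_\Omega\rho\dd x>\eps_0$. We show that $\Lambda\geq c$. Let $\dd\beta=(4\pi)^{-1}|v-v_*|\dd\sigma\dd v\dd v_*$, and let
\[
D(x)=\frac14\int(ff_*-f'f'_*)\log\frac{ff_*}{f'f'_*}\dd\beta
\]
be the entropy production, with the usual abbreviations $f_*=f(x,v_*)$, $f'=f(x,v')$ and $f'_*=f(x,v'_*)$. By \eqref{e:core}, $|\log f|\leq C_f(\vv^2+|v|^{-1})$ for some finite $C_f$. So we may test \eqref{e:boltz} with $1+\log f$ and symmetrize, which gives
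\[
\int_\Omega D\dd x=-\int_{\pO}\int_{\R^3}f\log f\;v\cdot n\dd v\dd S .
\]
At a point of the wall, $f=j\mu$ for incoming velocities. For outgoing velocities, $f$ and $j\mu$ have the same flux. Hence $\int f\log(f/j\mu)\,v\cdot n\dd v\geq0$ by Jensen's inequality (this is the Darroz\`es--Guiraud inequality, see \cite{CIP}). Also, $\int f\,v\cdot n\dd v=0$ and $|\log\mu|\leq C\vv^2$. With Lemma \ref{l:energy}, we obtain
\begin{equation}\label{e:entropy}
\int_\Omega D\dd x\leq-\int_{\pO}\int_{\R^3}f\log\mu\;v\cdot n\dd v\dd S\leq C\Lambda .
\end{equation}

Next, we bound $D$ from below. For $p,q>0$ and $\theta\geq0$,
\[
(p-q)\log\frac pq\geq p\log\frac pq-p+q\geq\theta p-e^\theta q .
\]
We use this on the set $\Sigma=\{|v'|\geq\frac18,\ |v'_*|\geq\frac18\}$, and discard the rest of the integral. Exchanging pre- and post-collisional velocities,
\[
\int_\Sigma f'f'_*\dd\beta=\iint_{|v|,|v_*|\geq1/8}|v-v_*|\,ff_*\dd v\dd v_*\leq CE(x)^2 .
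\]
For fixed $v$ and $v_*$, and $\sigma$ uniform on $\Sp$, each coordinate of $v'$ or $v'_*$ is uniformly distributed on an interval of length $|v-v_*|$. The probability that $\Sigma$ fails is therefore at most $1/(2|v-v_*|)$. If $|v|\leq\frac18$ and $v_*\in\mathcal A$, then $|v-v_*|\geq\frac78$. So, by \eqref{e:core},
\[
\int_\Sigma ff_*\dd\beta\geq\frac38\int_{|v|\leq1/8}f\dd v\int_{\mathcal A}f\dd v\geq c\Lambda\big(\rho(x)-64E(x)\big).
\]
Altogether,
\begin{equation}\label{e:Dlower}
D\geq c\,\theta\Lambda\,(\rho-64E)-Ce^\theta E^2 .
\end{equation}

Let $G=\{x\in\Omega: E(x)\leq\Gamma\Lambda\}$. By Lemma \ref{l:energy}, $|\Omega\setminus G|\leq C/\Gamma$. Since $\rho\leq m_0$, we can fix $\Gamma$ so that $\int_G\rho\dd x\geq\eps_0/2$. Integrate \eqref{e:Dlower} over $G$, use \eqref{e:entropy}, and divide by $\Lambda$:
\[
c\,\theta\eps_0\leq C+C\big(\theta+e^\theta\Gamma^2\big)\Lambda .
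\]
Choosing $\theta$ with $c\,\theta\eps_0=C+1$ gives $\Lambda\geq c$.

Since $m\leq m_0$, Steps 2 and 3 show that $\Lambda\geq cm$ in all cases.

\subsubsection*{Step 4: Spreading mass in $v$}
By \eqref{e:core}, we now have $j\geq cm$, and $f\geq cm\,e^{-b|v|^2}$ for $|v|\geq1$. Hence
\[
\nu[f](x,v)\geq cm\int_{\mathcal A}|v-w|\dd w\geq cm\vv .
\]
Let $|v|\leq1$. Every plane through $v$ meets $\mathcal A$ in a set of area $3\pi$. So $Q^+(f,f)(x,v)\geq cm^2$ for all $x$, by \eqref{e:carleman}. Since $\nu[f](x,v)\leq Cm$, the first inequality in \eqref{e:U2} gives $f(x,v)\geq cm$. This completes the proof. \qed

\subsection{Using Proposition \ref{p:mass} to obtain Theorem \ref{t:mass}}
Only the upper bound is left. The submultiplicativity of Gaussian weights used below is a standard device, see for instance \cite{GPV}.

\begin{proof}[Proof of Theorem \ref{t:mass}]
Let $g=f/m$. By \eqref{e:upper}, $\int\vv^2g\dd v\leq A$ for a constant $A\geq1$. By \eqref{e:U2}, $\lambda\leq Cm$, and the lower bound on $\nu[f]$,
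\begin{equation}\label{e:g}
g(x,v)\leq C_*e^{-|v|^2/b}+C_*\vv^{-1}\sup_yQ^+(g,g)(y,v).
\end{equation}
Fix $k\geq6$ for which Lemma \ref{l:weight} holds with parameters $A+1$ and $\eps=1/(2C_*)$. For $L>0$ and $0\leq\alpha\leq1/(2b)$, set
\[
W(v)=\exp\big(\alpha\min\{|v|^2,L^2\}\big),\qquad N(\alpha)=\sup\vv^kWg .
\]
For fixed $L$, the function $N$ is finite and continuous. If $|v|^2\leq|u|^2+|w|^2$, then $W(v)\leq W(u)W(w)$. Hence $WQ^+(g,g)\leq Q^+(Wg,Wg)$.

Multiply \eqref{e:g} by $W$ and apply Lemma \ref{l:weight} to $Wg$. We find $N_*$, independent of $\alpha$ and $L$, such that
\[
\sup_x\int\vv^2Wg\dd v\leq A+1\quad\Longrightarrow\quad N(\alpha)\leq\tfrac12N_*+\tfrac12N(\alpha)\quad\Longrightarrow\quad N(\alpha)\leq N_* .
\]
In particular, $N(0)\leq N_*$. Conversely, if $N(\alpha)\leq2N_*$, then
\[
\int\vv^2Wg\dd v\leq A+2N_*\int\vv^{2-k}\big(1-e^{-\alpha|v|^2}\big)\dd v\leq A+1,
\]
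provided that $\alpha\leq\alpha_0$, where $\alpha_0\in(0,1/(2b)]$ does not depend on $L$. By continuity, $N(\alpha_0)\leq N_*$. Letting $L\to\infty$ gives $f\leq N_*\,m\,e^{-\alpha_0|v|^2}$.
\end{proof}

\section{Existence and continuation of solutions}\label{s:exist}

Theorems \ref{t:exist} and \ref{t:cont} both follow from the next statement.

\begin{theorem}\label{t:exist2}
Let $m\in(0,\infty)$ and $M\in(0,\infty]$. There is a solution such that
\[
\max\Big\{\frac1m\max_{\Ob}\rho,\ \frac1M\int_\Omega\rho\dd x\Big\}=1 .
\]
\end{theorem}

We use the velocity averaging lemma \cite{GLPS} in the following form. If $h_i$ and $v\cdot\nabla_xh_i$ are bounded in $L^2_{\rm loc}(\Omega\times\R^3)$ and $\phi\in C_c(\R^3)$, then the functions $\int h_i\phi\dd v$ are precompact in $L^2_{\rm loc}(\Omega)$.

\begin{proof}
We look for $f=\kappa g$, where $\kappa>0$ and $\int_{\pO}j[g]\dd S=1$. For a function $g$ on $\Ob\times\R^3$ and a function $j$ on $\pO$, let
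\[
\mathcal N(g,j)=\max\Big\{\sup_x\int\vv^2g\dd v,\ \ \sup_{x,v}\frac1{\nu[g]},\ \ \sup_xj,\ \ \sup_x\frac1j\Big\}.
\]
By Lemma \ref{l:energy}, \eqref{e:upper} and Proposition \ref{p:mass}, applied with $m_0=m$, there is $A_0\geq1$ such that every nonzero solution $f$ with $\max\rho\leq m$ satisfies
\begin{equation}\label{e:A0}
\Lambda\leq A_0,\qquad\mathcal N\big(f/\Lambda,\ j[f]/\Lambda\big)\leq A_0 .
\end{equation}
We also take $A_0$ larger than two constants $C_1$ and $C_2$, which appear in Step 3 and depend only on $\Omega$ and $b$. Let $A=2A_0$.

\subsubsection*{Step 1: A truncated map}
Take $k_1$ from Lemma \ref{l:weight}, with $\eps=1/(2A(1+d))$. Let $\mathcal H$ be the set of $h\in L^\infty(\Omega\times\R^3)$ such that
\[
0\leq h\leq R_k\vv^{-k}\ \text{ for all integers }k\geq k_1,\qquad|v\cdot\nabla_xh|\leq R',
\]
with constants $R_k$ and $R'$ chosen below. This set is convex. In the weak-$*$ topology, it is compact and metrizable. Given $(\kappa,h,j)\in[0,A]\times\mathcal H\times C(\pO)$, define
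\[
\tilde h=\frac{h}{\max\{1,A^{-1}\int\vv^2h\dd v\}},\qquad\tilde\nu=\max\{\nu[\tilde h],A^{-1}\},\qquad\tilde\jmath=\min\{A,\max\{j,A^{-1}\}\}.
\]
Let $g$ be the right-hand side of \eqref{e:mild}, with $\nu[f]$, $Q^+(f,f)$ and $j$ replaced by $\kappa\tilde\nu$, $\kappa Q^+(\tilde h,\tilde h)$ and $\tilde\jmath$. Almost every ray from a given point meets a null subset of $\Omega$ in a set of length zero. So $g(x,v)$ is well defined for every $x\in\Ob$ and almost every $v$, and
\[
v\cdot\nabla_xg=\kappa\big(Q^+(\tilde h,\tilde h)-\tilde\nu g\big).
\]
Arguing as for \eqref{e:U1} and \eqref{e:U2}, and using $\min\{1,d/|v|\}\leq(1+d)\vv^{-1}$, we have
\[
g\leq Ab\,e^{-|v|^2/b}+A(1+d)\vv^{-1}\operatorname*{ess\,sup}_yQ^+(\tilde h,\tilde h)(y,v)\leq\big(\tfrac12R_k+B_k\big)\vv^{-k}.
\]
The last inequality is Lemma \ref{l:weight}, and $B_k$ does not depend on $R_k$. We set $R_k=2B_k$. Since $\tilde\nu\leq2A\vv$, the equation for $g$ bounds $|v\cdot\nabla_xg|$ by a constant, which we call $R'$. Thus $g\in\mathcal H$.

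The first term of \eqref{e:mild} also gives $g\geq c_A>0$ on $\Ob\times\mathcal A$. So $j[g]$ and $\nu[g]/\vv$ are bounded below, uniformly in $(\kappa,h,j)$. We define
\begin{gather*}
j^\sharp=\frac{j[g]}{\int_{\pO}j[g]\dd S},\qquad\Psi=\max\Big\{\frac\kappa m\sup_{\Ob}\rho[g],\ \ \frac\kappa M\int_\Omega\rho[g]\dd x,\ \ \frac{\mathcal N(g,j^\sharp)}A\Big\},\\
\kappa^\sharp=\min\{A,\max\{0,\kappa+1-\Psi\}\},\qquad\mathcal T(\kappa,h,j)=(\kappa^\sharp,g,j^\sharp).
\end{gather*}

\subsubsection*{Step 2: Continuity and compactness}
Write $g=a\,\tilde\jmath(x_b)+q$, where $a=e^{-\tau(\ell)}\mu(x_b,v)$ and $q$ is the integral term. Both $a$ and $q$ depend only on $(\kappa,h)$. Let $L^1_2=L^1(\R^3,\vv^2\dd v)$. We claim that if $(\kappa_i,h_i)\to(\kappa,h)$ and $x_i\to x$ in $\Ob$, then
\begin{equation}\label{e:conv}
a_i(x_i,\cdot)\to a(x,\cdot),\qquad q_i(x_i,\cdot)\to q(x,\cdot)\qquad\text{in }L^1_2 .
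\end{equation}
By the uniform bounds of Step 1, it suffices to prove this on $\{1/L\leq|v|\leq L\}$ for each $L$, and along a subsequence.

By the averaging lemma and a diagonal argument, we may assume that $h_i(y,\cdot)\rightharpoonup h(y,\cdot)$ for almost every $y$. The uniform decay implies the same for $\tilde h_i$. By Lemma \ref{l:gain}(b) and dominated convergence, the coefficients $\kappa_i\tilde\nu_i$ and $\kappa_iQ^+(\tilde h_i,\tilde h_i)$ converge in $L^1(\Omega;C(\overline B_L))$. They are uniformly bounded for $|v|\leq L$. In the same norm, their limits can be approximated by uniformly bounded, nonnegative continuous functions on $\Ob\times\overline B_L$.

For $1/L\leq|v|\leq L$, the values of $a$ and $q$ are Lipschitz functions of the coefficients, in the $L^1$ norm along the ray. By \eqref{e:polar}, a change of size $\delta$ in $L^1(\Omega;C(\overline B_L))$ therefore changes $a(x,\cdot)$ and $q(x,\cdot)$ by at most $C_L\delta^{1/3}$ in $L^1(\{1/L\leq|v|\leq L\})$, uniformly in $x$. For continuous coefficients, $a$ and $q$ are continuous at regular points, and almost every direction at $x$ is regular. This proves \eqref{e:conv}.

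Suppose in addition that $j_i\to j$ uniformly. Then $\tilde\jmath_i(x_b(x_i,\omega))\to\tilde\jmath(x_b(x,\omega))$ for almost every $\omega$, and so $g_i(x_i,\cdot)\to g(x,\cdot)$ in $L^1_2$. As the sequence $x_i$ was arbitrary, we conclude that $g\in C(\Ob;L^1_2)$ and that $g_i\to g$ in this space. With the lower bounds of Step 1, it follows that $j^\sharp$ and $\Psi$ depend continuously on $(\kappa,h,j)$. Hence $\mathcal T$ is continuous.

Next, take any sequence $(\kappa_i,h_i,j_i)$. Along a subsequence, $(\kappa_i,h_i)$ converges and $\tilde\jmath_i\rightharpoonup\bar\jmath$ weakly-$*$ in $L^\infty(\pO)$. Let $x_i\to x$ in $\pO$. Near a regular direction with $\omega\cdot n(x)>0$, the maps $x_b(x_i,\cdot)$ are local diffeomorphisms that converge in $C^1$. So
\[
\tilde\jmath_i(x_b(x_i,\cdot))\rightharpoonup\bar\jmath(x_b(x,\cdot))\qquad\text{weakly-$*$ on }\{\omega\cdot n(x)>0\}.
\]
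By \eqref{e:conv}, $j[g_i](x_i)$ converges to a limit that depends only on $x$. Thus $j[g_i]$ converges uniformly.

The set of all $j^\sharp$ is therefore precompact in $C(\pO)$, and its closed convex hull $\mathcal J$ is compact. By the Schauder--Tychonoff theorem, $\mathcal T$ has a fixed point $(\kappa,g,j)$ in $[0,A]\times\mathcal H\times\mathcal J$.

\subsubsection*{Step 3: The fixed point has $\kappa>0$}
Suppose that $\kappa=0$. Then $\kappa^\sharp=0$ forces $\Psi\geq1$. In this case $g=\mu(x_b,v)\tilde\jmath(x_b)$. By \eqref{e:mu} and \eqref{e:K}, $j[g]$ is comparable to $\mathcal K\tilde\jmath$, and conservation of mass gives $\int j[g]\dd S=\int\tilde\jmath\dd S$. In this step, the constants depend only on $\Omega$ and $b$.

Since $K$ is bounded, $j=j^\sharp\leq C_1$. As $C_1\leq A$, we have $j\leq\tilde\jmath\leq j+1$, and so $\int\tilde\jmath\dd S\leq1+|\pO|$. It follows that $j\geq c\,\mathcal Kj$. Since $\int j\dd S=1$, Lemma \ref{l:wall} gives $j\geq c$. Hence $\mathcal N(g,j)\leq C_2\leq A_0$, so that $\Psi\leq\frac12$. This is a contradiction.

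\subsubsection*{Step 4: The truncations are inactive}
Since $\kappa^\sharp=\kappa>0$, we have $\Psi\leq1$. Thus $\mathcal N(g,j)\leq A$, which means that $\tilde h=g$, $\tilde\nu=\nu[g]$ and $\tilde\jmath=j$. So $g$ solves
\[
v\cdot\nabla_xg=\kappa\big(Q^+(g,g)-\nu[g]g\big),
\]
with incoming values $\mu j$. Conservation of mass gives $\int j[g]\dd S=\int j\dd S=1$, and hence $j=j^\sharp=j[g]$. The coefficients $\nu[g]$ and $Q^+(g,g)$ are continuous, because $g\in C(\Ob;L^1_2)$. We may therefore use the integral formula to define $g$ at every point.

Then $f=\kappa g$ is a solution in the sense of Definition \ref{d:sol}, with $\Lambda=\kappa$ and $\max\rho\leq m$. By \eqref{e:A0}, $\kappa\leq A_0<A$ and $\mathcal N(g,j)\leq A/2$. The first inequality and $\kappa^\sharp=\kappa$ give $\Psi=1$. The second shows that this value is attained by one of the first two terms in the definition of $\Psi$.
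\end{proof}

\begin{proof}[Proof of Theorems \ref{t:exist} and \ref{t:cont}]
Theorem \ref{t:exist} is the case $M=\infty$ of Theorem \ref{t:exist2}.

Let $M<\infty$, and suppose that no solution has total mass $M$. For every $m$, the solution given by Theorem \ref{t:exist2} must then have total mass less than $M$ and $\max\rho=m$. This is alternative (ii). Finally, by Theorem \ref{t:mass}, a solution with $\max\rho=1$ has total mass at least $c(\Omega,b)>0$. So (ii) fails when $M\leq c(\Omega,b)$, and (i) holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ark83} L.~Arkeryd. $L^\infty$ estimates for the space-homogeneous Boltzmann equation. \emph{J. Stat. Phys.}, 31:347--361, 1983.

\bibitem{ACI} L.~Arkeryd, C.~Cercignani, and R.~Illner. Measure solutions of the steady Boltzmann equation in a slab. \emph{Comm. Math. Phys.}, 142:285--296, 1991.

\bibitem{AN98} L.~Arkeryd and A.~Nouri. The stationary Boltzmann equation in the slab with given weighted mass for hard and soft forces. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 27:533--556, 1998.

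\bibitem{AN00} L.~Arkeryd and A.~Nouri. $L^1$ solutions to the stationary Boltzmann equation in a slab. \emph{Ann. Fac. Sci. Toulouse Math. (6)}, 9:375--413, 2000.

\bibitem{AN02} L.~Arkeryd and A.~Nouri. The stationary Boltzmann equation in $\R^n$ with given indata. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 1:359--385, 2002.

\bibitem{AN05} L.~Arkeryd and A.~Nouri. A large data existence result for the stationary Boltzmann equation in a cylindrical geometry. \emph{Ark. Mat.}, 43:29--50, 2005.

\bibitem{BF} A.~Bernou and N.~Fournier. A coupling approach for the convergence to equilibrium for a collisionless gas. \emph{Ann. Appl. Probab.}, 32:764--811, 2022.

\bibitem{Briant} M.~Briant. Instantaneous filling of the vacuum for the full Boltzmann equation in convex domains. \emph{Arch. Ration. Mech. Anal.}, 218:985--1041, 2015.

\bibitem{Carleman} T.~Carleman. \emph{Probl\`emes math\'ematiques dans la th\'eorie cin\'etique des gaz}. Almqvist \& Wiksell, Uppsala, 1957.

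\bibitem{CIP} C.~Cercignani, R.~Illner, and M.~Pulvirenti. \emph{The mathematical theory of dilute gases}. Springer, New York, 1994.

\bibitem{Christ} M.~Christ. Estimates for the $k$-plane transform. \emph{Indiana Univ. Math. J.}, 33:891--910, 1984.

\bibitem{DHWZ} R.~Duan, F.~Huang, Y.~Wang, and Z.~Zhang. Effects of soft interaction and non-isothermal boundary upon long-time dynamics of rarefied gas. \emph{Arch. Ration. Mech. Anal.}, 234:925--1006, 2019.

\bibitem{EGKM} R.~Esposito, Y.~Guo, C.~Kim, and R.~Marra. Non-isothermal boundary in the Boltzmann theory and Fourier law. \emph{Comm. Math. Phys.}, 323:177--239, 2013.

\bibitem{EM} R.~Esposito and R.~Marra. Stationary non equilibrium states in kinetic theory. \emph{J. Stat. Phys.}, 180:773--809, 2020.

\bibitem{GPV} I.~M. Gamba, V.~Panferov, and C.~Villani. Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation. \emph{Arch. Ration. Mech. Anal.}, 194:253--282, 2009.

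\bibitem{Gardner} R.~J. Gardner. \emph{Geometric tomography}. Cambridge University Press, second edition, 2006.

\bibitem{GH} W.~Golding and C.~Henderson. Global smooth solutions to the inhomogeneous Landau-Fermi-Dirac equation. Preprint, arXiv:2608.31071, 2026.

\bibitem{GLPS} F.~Golse, P.-L. Lions, B.~Perthame, and R.~Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.}, 76:110--125, 1988.

\bibitem{Guiraud} J.-P. Guiraud. Probl\`eme aux limites int\'erieur pour l'\'equation de Boltzmann en r\'egime stationnaire, faiblement non lin\'eaire. \emph{J. M\'ecanique}, 11:183--231, 1972.

\bibitem{Guo} Y.~Guo. Decay and continuity of the Boltzmann equation in bounded domains. \emph{Arch. Ration. Mech. Anal.}, 197:713--809, 2010.

\bibitem{HST} C.~Henderson, S.~Snelson, and A.~Tarfulea. Local existence, lower mass bounds, and a new continuation criterion for the Landau equation. \emph{J. Differential Equations}, 266:1536--1577, 2019.

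\bibitem{HST2} C.~Henderson, S.~Snelson, and A.~Tarfulea. Self-generating lower bounds and continuation for the Boltzmann equation. \emph{Calc. Var. Partial Differential Equations}, 59:Paper No. 191, 2020.

\bibitem{KimSeo} C.~Kim and J.~Seo. Boundary-driven nonequilibrium for the Coulomb Landau equation. Preprint, arXiv:2610.30111, 2026.

\bibitem{Lions} P.-L. Lions. Compactness in Boltzmann's equation via Fourier integral operators and applications. I. \emph{J. Math. Kyoto Univ.}, 34:391--427, 1994.

\bibitem{Maslova} N.~B. Maslova. \emph{Nonlinear evolution equations: kinetic approach}. World Scientific, 1993.

\bibitem{Medina} R.~Medina. The Boltzmann equation with non-isothermal Maxwell boundary conditions. Preprint, arXiv:2604.13572, 2026.

\bibitem{Mouhot} C.~Mouhot. Quantitative lower bounds for the full Boltzmann equation. I. Periodic boundary conditions. \emph{Comm. Partial Differential Equations}, 30:881--917, 2005.

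\bibitem{PW} A.~Pulvirenti and B.~Wennberg. A Maxwellian lower bound for solutions to the Boltzmann equation. \emph{Comm. Math. Phys.}, 183:145--160, 1997.

\end{thebibliography}

\end{document}
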